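\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\X}{\mathbb X}
\newcommand{\price}{\mathcal R}
\newcommand{\energy}{\mathcal E}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ii}{\mathrm i}

\title{The optimal rate of aggregation for an arbitrary set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Gaussian regression with fixed design, we determine which oracle
inequalities with leading constant one are possible, for any given set of
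candidates. The answer holds up to absolute constants in the remainder term
and in the noise level. For a star-shaped set, such as a convex set or the
sparse vectors of a given design, it yields the optimal rate of aggregation up
to an absolute constant. The rate solves a fixed point equation for an
effective cardinality, defined by a quadratic energy. It is determined neither
by covering numbers nor by Gaussian widths. For classes of entropy
$\varepsilon^{-\alpha}$ with $\alpha>2$, the worst-case rate is
$n^{-4/(3\alpha+2)}$, while procedures with values in the convex hull are
limited to $n^{-1/\alpha}$. The same argument shows that the second moment
method locates the minimax detection threshold of any set of Gaussian means
within the optimal factor $\sqrt2$.
\end{abstract}

\section{Introduction}

Fix an integer $n\ge1$ and suppose that we observe
\begin{equation}\label{eq:model}
 y=\mu+\xi,\qquad \xi\sim\mathcal N(0,\sigma^2I_n),
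\end{equation}
where $\sigma>0$ is known and $\mu\in\R^n$ is arbitrary. We write $|\cdot|$
for the Euclidean norm, $B(z,r)$ for the closed ball, and
$d_F(z)=\inf_{f\in F}|z-f|$. Losses are not normalized, so they should be
divided by $n$ to obtain the usual prediction losses. The letter $g$ stands
for a standard normal vector, and $w(T)=\E\sup_{t\in T}g^\top t$ is the
Gaussian width of $T$. The letters $c,C$ denote positive absolute constants
that may change from line to line.

A nonempty set $F\subset\R^n$ of candidates is given. It may be a finite
dictionary, a convex hull, a set of vectors $\X\beta$ for an $n\times p$
design matrix $\X$, or a function class evaluated at the design points. The
mean need not be close to $F$. A \emph{sharp oracle inequality} with remainder
$\Delta:F\to[0,\infty)$ is a bound
\begin{equation}\label{eq:soi}
 \E_\mu|\hat\mu-\mu|^2\le\inf_{f\in F}\big(|f-\mu|^2+\Delta(f)\big)
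 \qquad\text{for all }\mu\in\R^n .
\end{equation}

\citet{bellec16} obtains a high probability bound of this form for any
data-driven collection of supports, with $\Delta(\X\beta)$ of order
$\sigma^2|\beta|_0\log(ep/|\beta|_0)$, where $|\beta|_0$ counts the nonzero
coordinates. He uses it to compete with the whole Lasso path. That work is
motivated by correlated designs, yet its remainder is the same for every $\X$.
This is typical of aggregation theory. The optimal rates of
\citet{nemirovski00}, \citet{tsybakov03} and \citet{rt11}, and those of
\citet{peng26} for affine estimators, are optimal for the least favorable
dictionary of a given size or rank. They leave open what can be achieved for
the dictionary at hand.

\begin{problem}[Price of aggregation of a given set]\label{pb:1}
For every $F$, find the order of
\[
 \price_\sigma(F)=\inf_{\hat\mu}\ \sup_{\mu\in\R^n}
 \Big(\E_\mu|\hat\mu-\mu|^2-d_F(\mu)^2\Big),
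\]
where the infimum is over all estimators.
\end{problem}

\begin{problem}[Attainable remainders]\label{pb:2}
For every $F$, describe the functions $\Delta$ for which some estimator
satisfies \eqref{eq:soi}, in expectation or with high probability.
\end{problem}

If the supremum in Problem~\ref{pb:1} is restricted to $\mu\in F$, we recover
the minimax risk, for which there is a general theory. Following
\citet{lecam73} and \citet{birge83}, it is given by a fixed point equation for
the local metric entropy; see \citet{neykov23} for convex sets and
\citet{pn24} for star-shaped sets. For unrestricted $\mu$, general upper
bounds come from localized Gaussian widths \citep{chatterjee14,bellec18},
offset complexities \citep{lrs15} and localized priors \citep{mvz23}. With
random design, \citet{rst17} show that the price of aggregation can exceed the
minimax risk by a power of $n$. For sequential prediction of arbitrary
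sequences under logarithmic loss, \citet{mourtada23} characterizes the regret
by the Wills functional. Misspecification under that loss is studied by
\citet{fp21} and \citet{vf26}. We know of no earlier matching bounds on
$\price_\sigma(F)$ for general $F$, even among convex sets.

We solve both problems, up to absolute constants that do not depend on $n$.
\begin{itemize}
\item Section~\ref{s:bounded} defines the effective cardinality
$N_\sigma(T)$. For every set $T$ of radius at most $r$,
\[
 \sigma^2\log N_\sigma(T)-r^2/2\ \le\ \price_\sigma(T)\ \le\
 2\sigma^2\log N_\sigma(T).
\]
An example shows that neither covering numbers nor Gaussian widths can play
this role.
\item Section~\ref{s:general} contains the main result. A local bound on the
effective cardinality is necessary and sufficient for \eqref{eq:soi}, up to
constants in $\Delta$ and $\sigma$. It determines $\price_\sigma(F)$ up to a
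constant factor for every star-shaped $F$.
\item Section~\ref{s:entropy} finds the rate of aggregation for classes of
large entropy. It lies strictly between the minimax estimation rate and the
rate of least squares, exponential weights or $Q$-aggregation over $F$.
\item Section~\ref{s:detection} proves a general converse to the second moment
method in signal detection.
\end{itemize}
Short arguments are given in the text and the others in the appendix.

\section{Aggregation over a bounded set}\label{s:bounded}

\begin{definition}\label{def:N}
Let $T\subset\R^n$ be bounded and nonempty. For a finitely supported
probability measure $\pi$ on $\R^n$, let $Z,Z'$ be independent with law $\pi$
and set
\[
 \energy_\sigma(\pi)=\E\exp\Big(\frac{d_T(Z)^2+d_T(Z')^2-|Z-Z'|^2}{4\sigma^2}\Big).
\]
The \emph{effective cardinality} of $T$ is
$N_\sigma(T)=1/\inf_\pi\energy_\sigma(\pi)$. We put $N_\sigma(\emptyset)=1$.
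\end{definition}

The quantity $N_\sigma(T)$ is at least one, increases with $T$, is invariant
under translations, and satisfies $N_{t\sigma}(tT)=N_\sigma(T)$. It is finite
and at most $\#T$ by Proposition~\ref{prop:upper} below. If $\pi$ were
confined to $T$, its logarithm would be the cutoff rate of a Gaussian channel
with input set $T$ \citep{gallager68}. Here $\pi$ may leave $T$ at a cost, and
this is what accounts for misspecification.

\begin{theorem}\label{thm:bounded}
Let $\sigma>0$ and let $T$ be a nonempty subset of a ball of radius $r$ in
$\R^n$. There is an estimator such that
\begin{equation}\label{eq:upper}
 \E_\mu|\hat\mu-\mu|^2\le d_T(\mu)^2+2\sigma^2\log N_\sigma(T)
 \qquad\text{for all }\mu\in\R^n.
\end{equation}
Conversely, if $s>0$ and $\theta\in(0,1)$ satisfy
$2s^2\theta^2\le(1-\theta)\sigma^2$, then
\begin{equation}\label{eq:lower}
 \price_\sigma(T)\ge2\theta s^2\log N_s(T)-(1-\theta)r^2 .
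\end{equation}
In particular, $\price_\sigma(T)\ge\sigma^2\log N_\sigma(T)-r^2/2$.
\end{theorem}

The estimator is built in three steps. Minimizing $\energy_\sigma$ is a convex
quadratic problem, whose dual solution is an entire function $\Phi$ on
$\mathbf C^n$. Averaging $|\Phi|^2$ over an imaginary Gaussian noise produces
a probability density on $\R^n$. The estimate of $\xi$ is the image of $y$
under the triangular map that transports this density to the law of the noise.

Both sides of the quadratic problem are usable. Write
\begin{equation}\label{eq:h}
 h(z)=|z|^2-d_T(z)^2=\sup_{t\in T}\big(2z^\top t-|t|^2\big).
\end{equation}
The exponent in Definition~\ref{def:N} equals
$(2Z^\top Z'-h(Z)-h(Z'))/(4\sigma^2)$. Hence any $\pi$ under which $h(Z)\ge H$
almost surely gives
\begin{equation}\label{eq:prior}
 \log N_1(T)\ge H/2-\log\E e^{Z^\top Z'/2}.
\end{equation}
A simple dual certificate gives the following bound in the other direction.

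\begin{proposition}\label{prop:upper}
If $T\subset T_0+B(0,\rho)$ with $T_0$ bounded and nonempty and $\rho\ge0$,
then
\[
 \sigma^2\log N_\sigma(T)\le
 \min\big(\sigma^2\log\#T_0,\ \sqrt2\,\sigma w(T_0)\big)+(\sigma^2\rho^4n)^{1/3}.
\]
\end{proposition}

The case $\rho=0$ recovers the familiar remainders $\sigma^2\log\#T$ and
$\sigma w(T)$. The last term can be much smaller than both.

The next example explains why a new quantity is needed. Let $\sigma=1$ and let
$T_1$ be the canonical basis of $\R^n$. Take $Z$ uniform on
$\sqrt{2\log n}\,T_1$. Then $h(Z)=2\sqrt{2\log n}-1$ and
$\E e^{Z^\top Z'/2}\le2$, so \eqref{eq:prior} and Theorem~\ref{thm:bounded}
give
\[
 \price_1(T_1)\ge\sqrt{2\log n}-2 .
\]
For large $n$, let $T_2$ consist of $n$ unit vectors in a subspace of
dimension at most $C\log n$, with pairwise inner products in $[-0.01,0.01]$.
Normalized random sign vectors provide such a set. Apply \eqref{eq:upper} and
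Proposition~\ref{prop:upper} in this subspace, with $T_0=\{0\}$, and estimate
the orthogonal component of $\mu$ by zero. We obtain
\[
 \price_1(T_2)\le C(\log n)^{1/3}.
\]
The pairwise distances in $T_1$ and $T_2$ agree to within one percent. Thus
Problem~\ref{pb:1} cannot be answered by a quantity that is stable under small
distortions of these distances. This rules out the usual functionals of the
metric entropy and the Gaussian width.

The Gaussian width does govern procedures that average the candidates, as
exponential weights \citep{lb06} and $Q$-aggregation \citep{drz12} do.

\begin{proposition}\label{prop:hull}
If $T\subset B(0,r)$ and $\hat\mu$ takes its values in the closed convex hull
of $T$, then
\[
 \sup_\mu\big(\E_\mu|\hat\mu-\mu|^2-d_T(\mu)^2\big)\ge(2-\sqrt2)\,\sigma w(T)-r^2 .
\]
\end{proposition}
\begin{proof}
Draw $\mu\sim\mathcal N(0,\sigma^2I_n)$, so that $\E[\mu\mid y]=y/2$. The
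average excess risk is $\E|\hat\mu|^2-\E\,y^\top\hat\mu+\E h(\mu)$. We have
$\E\,y^\top\hat\mu\le\sqrt2\sigma w(T)$ and $\E h(\mu)\ge2\sigma w(T)-r^2$.
\end{proof}

\section{Aggregation over an arbitrary set}\label{s:general}

The two bounds of Theorem~\ref{thm:bounded} match when the radius is small
compared with the price. We now remove the radius by localization.

\begin{definition}\label{def:K}
Let $\Delta:F\to[0,\infty)$ and $s>0$. Set
$F(z,r)=\{f\in F:|f-z|\le r,\ \Delta(f)\le r^2\}$. We say that $\Delta$
satisfies condition $K(s)$ if
\[
 s^2\log N_s\big(F(z,r)\big)\le r^2/32\qquad\text{for all }z\in\R^n,\ r>0 .
\]
\end{definition}

\begin{theorem}\label{thm:main}
Let $n\ge1$ and $\sigma>0$. Let $F$ be any nonempty subset of $\R^n$ and let
$\Delta:F\to[0,\infty)$ be any function. Put $C_0=2500$.
\begin{enumerate}
\item[(i)] Assume that $\Delta$ satisfies $K(8\sigma)$. There is an estimator
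such that, for all $\mu\in\R^n$ and $x>0$, with probability at least
$1-e^{-x}$,
\begin{equation}\label{eq:main}
 |\hat\mu-\mu|^2\le\inf_{f\in F}\big(|f-\mu|^2+6\Delta(f)\big)+C_0\sigma^2(1+x).
\end{equation}
It also satisfies \eqref{eq:soi} with remainder $6\Delta+C_0\sigma^2$.
\item[(ii)] If some estimator satisfies \eqref{eq:soi} with remainder
$\Delta$, then $33\Delta$ satisfies $K(\sigma/8)$.
\end{enumerate}
\end{theorem}

This answers Problem~\ref{pb:2}. The usual sufficient condition for
\eqref{eq:soi} asks that the weights $e^{-\Delta(f)/(C\sigma^2)}$ sum to at
most one. Condition $K$ replaces it by a requirement that is also necessary.
Combining (ii) and (i), every sharp oracle inequality in expectation has a
version with exponential deviations, up to constants in the remainder and the
noise level and an additive term of order $\sigma^2$. Individual procedures
such as exponential weights do not have this property \citep{drz12}.

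For Problem~\ref{pb:1}, define the critical radius
\begin{equation}\label{eq:radius}
 r_\sigma(F)=\sup\Big\{r>0:\ \sup_{z\in\R^n}\sigma^2\log
 N_\sigma\big(F\cap B(z,r)\big)>r^2/32\Big\},
\end{equation}
with $\sup\emptyset=0$. It is finite by Proposition~\ref{prop:upper}. Recall
that $F$ is star-shaped if it has a point $f_0$ such that the segment from
$f_0$ to any point of $F$ lies in $F$.

\begin{theorem}\label{thm:rate}
For every $n\ge1$, $\sigma>0$ and nonempty $F\subset\R^n$,
\begin{equation}\label{eq:sandwich}
 \tfrac1{33}\,r_{\sigma/8}(F)^2\le\price_\sigma(F)\le6\,r_{8\sigma}(F)^2+C_0\sigma^2 .
\end{equation}
If $F$ is star-shaped, then
\begin{equation}\label{eq:star}
 c\,r_\sigma(F)^2\le\price_\sigma(F)\le C\,r_\sigma(F)^2 .
\end{equation}
\end{theorem}

\begin{proof}
Every constant function $\Delta>r_{8\sigma}(F)^2$ satisfies $K(8\sigma)$, and
every constant $\Delta>\price_\sigma(F)$ is attainable in \eqref{eq:soi}.
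Theorem~\ref{thm:main} therefore gives \eqref{eq:sandwich}.

Let $F$ be star-shaped, with $f_0=0$ after a translation. For $t\ge1$ we have
$F\subset tF$, so
\begin{equation}\label{eq:scaling}
 \price_{t\sigma}(F)\le\price_{t\sigma}(tF)=t^2\price_\sigma(F).
\end{equation}
Together with \eqref{eq:sandwich} at the levels $8\sigma$ and $\sigma/8$, this
yields
\[
 r_\sigma(F)^2\le33\cdot64\,\price_\sigma(F),\qquad
 \price_\sigma(F)\le384\,r_\sigma(F)^2+C_0\sigma^2 .
\]
It remains to prove the upper bound when $r_\sigma(F)<\sigma/2$.

Suppose that two points of $F$ are at distance $t\in(0,\sigma]$. They lie in a
ball of radius $t/2$. The uniform law on them has energy
$(1+e^{-t^2/(4\sigma^2)})/2\le e^{-t^2/(16\sigma^2)}$, so $r_\sigma(F)\ge t/2$.
As $F$ is connected, it follows that
\begin{equation}\label{eq:diam}
 2r_\sigma(F)\ge\min(\sigma,\operatorname{diam}F).
\end{equation}
If $r_\sigma(F)<\sigma/2$, then $F$ lies in a ball of radius $r$ for every
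$r>2r_\sigma(F)$. By \eqref{eq:upper} and \eqref{eq:radius},
$\price_\sigma(F)\le r^2/16$ for all such $r$.
\end{proof}

Equation \eqref{eq:star} covers all convex sets, and the images of all
$\ell_q$ balls, $0\le q\le\infty$, under all design matrices. Moreover, the
optimal rates of nested sets can be attained simultaneously.

\begin{corollary}\label{cor:nested}
Let $F_0\subset\dots\subset F_m$ be star-shaped. There is an estimator such
that, for all $\mu$ and $x>0$, with probability at least $1-e^{-x}$,
\[
 |\hat\mu-\mu|^2\le\min_{0\le k\le m}\big(d_{F_k}(\mu)^2+C\price_\sigma(F_k)\big)
 +C\sigma^2(1+x).
\]
\end{corollary}
\begin{proof}
On $F=F_m$, put $\Delta(f)=r_{8\sigma}(F_k)^2+\sigma^2$, where $k$ is the
first index with $f\in F_k$. These values are nondecreasing in $k$. Each
nonempty $F(z,r)$ thus equals $F_k\cap B(z,r)$ for some $k$ with
$r>r_{8\sigma}(F_k)$, so $K(8\sigma)$ holds. Finally,
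$r_{8\sigma}(F_k)^2\le C\price_\sigma(F_k)$ by \eqref{eq:sandwich} and
\eqref{eq:scaling}.
\end{proof}

\subsection{Aggregation of supports for a given design}

Let $\X\ne0$ be an $n\times p$ matrix and let
$\Sigma_k=\{\X\beta:|\beta|_0\le k\}$. Let $D_k(\X)$ be the logarithm of the
largest number of points of $\Sigma_k$ that lie in a ball of radius one and
have pairwise distances greater than $1/2$.

\begin{corollary}\label{cor:design}
For $1\le k\le p$ we have
$c\sigma^2D_k(\X)\le\price_\sigma(\Sigma_k)\le C\sigma^2D_k(\X)$. There is an
estimator such that, for all $\mu$ and $x>0$, with probability at least
$1-e^{-x}$,
\begin{equation}\label{eq:design}
 |\hat\mu-\mu|^2\le\min_{\beta\in\R^p}
 \big(|\X\beta-\mu|^2+C\sigma^2D_{|\beta|_0}(\X)\big)+C\sigma^2(1+x).
\end{equation}
\end{corollary}
\begin{proof}
Write $D=D_k(\X)$. Since $\Sigma_k$ is a cone, $\Sigma_k\cap B(z,r)$ can be
covered by at most $e^{jD}$ balls of radius $2^{-j}r$. By Dudley's entropy
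bound its width is at most $Cr\sqrt D$. Proposition~\ref{prop:upper} then
gives $r_\sigma(\Sigma_k)\le C\sigma\sqrt D$. Conversely,
$t=10r_\sigma(\Sigma_k)$ is at least $5\sigma$ by \eqref{eq:diam}, and
Lemma~\ref{lem:packing} gives $D\le t^2/(16\sigma^2)$. Apply
Theorem~\ref{thm:rate} and Corollary~\ref{cor:nested}.
\end{proof}

The minimum in \eqref{eq:design} runs over all $\beta$. It therefore covers
every data-driven support and every point of the Lasso path. By a volume
comparison, $D_k(\X)\le k\log(5ep/k)$. For Gaussian noise, the remainder is
thus never of larger order than that of \citet{bellec16}, and it is optimal
for each design and each sparsity level. For these cones, scale invariance
makes the entropy, the width and the effective cardinality lead to the same
rate. We turn to a case where they lead to three different rates.

\section{Rates of aggregation under an entropy condition}\label{s:entropy}

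In this section $\sigma=1$. Let $\mathcal F_{n,\alpha}$ be the collection of
nonempty sets $F\subset\R^n$ that can be covered by at most
$\exp(\varepsilon^{-\alpha})$ balls of radius $\varepsilon\sqrt n$, for every
$\varepsilon>0$. In the well-specified model, this condition corresponds to
the normalized risk $n^{-2/(\alpha+2)}$ \citep{birge83,yb99}. When $\alpha>2$,
Dudley's bound gives only $n^{-1/\alpha}$ for aggregation. This is also the
rate obtained with random design by \citet{rst17}.

\begin{theorem}\label{thm:entropy}
Let $\alpha>2$. There is $C_\alpha$ such that, for all sufficiently large $n$,
\[
 \tfrac12\,n^{-4/(3\alpha+2)}\le\sup_{F\in\mathcal F_{n,\alpha}}\frac{\price_1(F)}n
 \le C_\alpha\,n^{-4/(3\alpha+2)} .
\]
Furthermore, there is a convex $F\in\mathcal F_{n,\alpha}$ such that every
estimator with values in $F$ satisfies
$\sup_\mu(\E_\mu|\hat\mu-\mu|^2-d_F(\mu)^2)/n\ge c\,n^{-1/\alpha}$.
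\end{theorem}

\begin{proof}
Put $\tau=n^{-1/(3\alpha+2)}$ and $\varepsilon=\tau^3$, so that
$n\tau^2=\varepsilon^{-\alpha}$.

For the upper bound, let $T_0$ be a maximal subset of $F$ with pairwise
distances greater than $\rho=2\varepsilon\sqrt n$. Then
$F\subset T_0+B(0,\rho)$ and $\log\#T_0\le\varepsilon^{-\alpha}$. Dudley's
bound gives
\[
 w(T_0)\le C\sqrt n\int_0^\infty\max(\delta,\varepsilon)^{-\alpha/2}\,d\delta
 \le C_\alpha\sqrt n\,\varepsilon^{1-\alpha/2}=C_\alpha n\tau^4 .
\]
Also $(\rho^4n)^{1/3}=16^{1/3}n\tau^4$. We conclude by \eqref{eq:upper} and
Proposition~\ref{prop:upper}.

For the lower bound, let $M=\lfloor e^{n\tau^2}\rfloor$ and draw
$\omega_1,\dots,\omega_M$ independently and uniformly from $\{-1,1\}^n$. The
set $F=\{\varepsilon\omega_j:j\le M\}$ lies in $B(0,\varepsilon\sqrt n)$ and
has at most $\exp(\varepsilon^{-\alpha})$ points, so it belongs to
$\mathcal F_{n,\alpha}$. Let $Z=\tau\omega_J$ with $J$ uniform. Averaged over
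the $\om_j$, the quantity $\E e^{Z^\top Z'/2}$ is at most
\[
 e^{n\tau^2/2}/M+\cosh(\tau^2/2)^n\le2e^{n\tau^4/8}
\]
for large $n$. Fix a realization that satisfies this bound. We have
$h(Z)\ge n(2\tau^4-\tau^6)$. By \eqref{eq:prior} and
Theorem~\ref{thm:bounded},
\[
 \price_1(F)\ge n\tau^4(7/8-\tau^2)-\log2 .
\]
This suffices, since $\tau\to0$ and $n\tau^4\to\infty$.

Finally, let $F=B(0,\varepsilon_0\sqrt n)$ with
$\varepsilon_0=n^{-1/\alpha}/3$. For $\delta<\varepsilon_0$, its entropy at
radius $\delta\sqrt n$ is at most
$n\log(3\varepsilon_0/\delta)\le n(3\varepsilon_0/\delta)^\alpha=\delta^{-\alpha}$.
As $w(F)\ge\varepsilon_0n/2$, Proposition~\ref{prop:hull} gives the last
claim.
\end{proof}

For $\alpha>2$ we have $1/\alpha<4/(3\alpha+2)<2/(\alpha+2)$. Misspecification
thus costs a power of $n$, and staying in the convex hull costs another.

\section{A converse to the second moment method}\label{s:detection}

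Again let $\sigma=1$. For a nonempty set $\Theta\subset\R^n$, consider testing
$\mu=0$ against $\mu\in\Theta$. Set
\[
 \mathrm{err}(\Theta)=\inf_{\phi}\Big(\Prob_0(\phi=1)+\sup_{\mu\in\Theta}\Prob_\mu(\phi=0)\Big),
 \qquad V(\Theta)=\inf_\pi\E e^{Z^\top Z'} .
\]
Here $\phi$ ranges over all tests, and $Z,Z'$ are independent with a finitely
supported law $\pi$ on $\Theta$. The second moment method \citep{is03} proves
that consistent detection is impossible by bounding $V(\Theta)$. The lemma
behind \eqref{eq:upper} shows that this method loses at most a factor $\sqrt2$
in signal strength, whatever the set $\Theta$.

\begin{theorem}\label{thm:detection}
For every nonempty $\Theta\subset\R^n$ and every $\lambda>\sqrt2$,
\[
 \mathrm{err}(\Theta)\ge\frac1{2V(\Theta)},\qquad
 \mathrm{err}(\lambda\Theta)\le2\,V(\Theta)^{-(1-2/\lambda^2)} .
\]
\end{theorem}

\begin{proof}
The first bound is classical. The two errors of a test between $\Prob_0$ and
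the mixture $\Prob_\pi$ sum to at least $\frac12e^{-\KL(\Prob_\pi\|\Prob_0)}$
\citep[Lemma~2.6]{tsybakov09}. By Jensen's inequality, this divergence is at
most $\log\E_0(d\Prob_\pi/d\Prob_0)^2=\log\E e^{Z^\top Z'}$.

For the second bound, write $V=V(\Theta)$, which is at least one by Jensen's
inequality. Lemma~\ref{lem:complex}, with $A=\sqrt2\,\Theta$ and $b=0$,
provides $L>0$ such that $\E L(g)=1$ and $\E\log L(\sqrt2z+g)\ge\log V$ for
all $z\in\Theta$. Put $\rho=\sqrt2/\lambda$, $q=\rho^{-2}-1$ and
\[
 \tilde L(y)=\E_gL\big(\rho y+\sqrt{1-\rho^2}\,g\big).
\]
Then $\E_0\tilde L=1$, and Lemma~\ref{lem:borell} gives
$\E_{\lambda z}\tilde L^{-q}\le V^{-q}$ for $z\in\Theta$. Reject when
$\tilde L>V^{1-\rho^2}$. By Markov's inequality, each error is at most
$V^{-(1-\rho^2)}$.
\end{proof}

The constant $\sqrt2$ cannot be improved. For $\Theta=\{ae_1,\dots,ae_n\}$ we
have $V(\Theta)=1+(e^{a^2}-1)/n$, which diverges when
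$a=(1+\varepsilon)\sqrt{\log n}$. The detection threshold for this set is
$\sqrt{2\log n}$ \citep{is03}.

\section{Concluding remarks}

Theorems~\ref{thm:main} and~\ref{thm:rate} reduce the existence of a sharp
oracle inequality to a local quadratic problem. They do for misspecified
Gaussian regression what the local entropy equation does for the
well-specified model.

The results have two limitations. First, the noise is Gaussian with known
variance, whereas \citet{bellec16} allows subgaussian noise. Normality is used
in Lemmas~\ref{lem:complex} and~\ref{lem:transport} and in the splitting of
the observation. We do not claim that the same rates hold uniformly over
subgaussian laws. Second, the estimators are not claimed to be computable in
polynomial time. It remains to determine for which sets an efficient procedure
attains $r_\sigma(F)^2$.

\appendix

\section{Proof of Theorem~\ref{thm:bounded} and Proposition~\ref{prop:upper}}

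\begin{proof}[Proof of \eqref{eq:upper}]
By scaling, take $\sigma=1$. Apply Lemma~\ref{lem:complex} with $A=\R^n$ and
$b=h/2$, where $h$ is given by \eqref{eq:h}. The infimum in that lemma is
$V=1/N_1(T)$, which is positive by Proposition~\ref{prop:upper}. We obtain a
probability measure $Q(dy)=L(y)\Prob_0(dy)$ with a positive density such that,
for all $\mu$,
\[
 \KL(\Prob_\mu\|Q)=\frac{|\mu|^2}2-\E\log L(\mu+g)
 \le\frac{|\mu|^2-h(\mu)}2+\log N_1(T)
 =\frac{d_T(\mu)^2}2+\log N_1(T).
\]
Lemma~\ref{lem:transport} turns $Q$ into the required estimator.
\end{proof}

\begin{proof}[Proof of \eqref{eq:lower}]
Translate so that $T\subset B(0,r)$. Let $Z$ have a finitely supported law
$\pi$, and let $y$ follow \eqref{eq:model} with $\mu=\theta Z$. Let $Z'$ be a
conditionally independent copy of $Z$ given $y$, and put
\[
 \kappa=\E Z^\top Z'=\E\big|\E[Z\mid y]\big|^2\ge0 .
\]
The Bayes risk is $\theta^2(\E|Z|^2-\kappa)$. By \eqref{eq:h},
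$h(\theta z)\ge\theta h(z)-(1-\theta)r^2$. Therefore
\begin{equation}\label{eq:bayes}
 \price_\sigma(T)\ge\E h(\theta Z)-\theta^2\kappa
 \ge\theta\big(\E h(Z)-\theta\kappa\big)-(1-\theta)r^2 .
\end{equation}

Let $\nu$ be the joint law of $(Z,Z')$. Both of its marginals are $\pi$, and
Lemma~\ref{lem:replica} gives
$\KL(\nu\|\pi\otimes\pi)\le\theta^2\kappa/\sigma^2$. Apply the entropy
inequality
$\E_\nu u\le\KL(\nu\|\pi\otimes\pi)+\log\E_{\pi\otimes\pi}e^{u}$ to
$u(z,z')=(2z^\top z'-h(z)-h(z'))/(4s^2)$. After multiplication by $2s^2$,
\[
 \kappa-\E h(Z)\le\frac{2s^2\theta^2}{\sigma^2}\kappa+2s^2\log\energy_s(\pi)
 \le(1-\theta)\kappa+2s^2\log\energy_s(\pi).
\]
Thus $\E h(Z)-\theta\kappa\ge-2s^2\log\energy_s(\pi)$. Substitute this in
\eqref{eq:bayes} and optimize over $\pi$. The last assertion of the theorem is
the case $s=\sigma$, $\theta=1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
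Take $\sigma=1$ and $\lambda>0$. Let $u_z$ and $v_t$ be the square roots of
the densities of $\mathcal N(z,\frac12I_n)$ and $\mathcal N(t,b^2I_n)$, where
$b^2=\frac12+\lambda$. In $L^2(\R^n)$,
\[
 \langle u_z,u_{z'}\rangle=e^{-|z-z'|^2/4},\qquad
 \langle v_t,u_z\rangle=\Big(\frac{1+2\lambda}{(1+\lambda)^2}\Big)^{n/4}
 \exp\Big(-\frac{|z-t|^2}{4(1+\lambda)}\Big).
\]
The prefactor is at least $e^{-n\lambda^2/4}$. Moreover,
$d_{T_0}^2\le(d_T+\rho)^2\le(1+\lambda)(d_T^2+\rho^2/\lambda)$. The function
$v=\sup_{t\in T_0}v_t$ therefore satisfies, for every $z$,
\[
 \big\langle v,\,e^{d_T(z)^2/4}u_z\big\rangle\ge
 \exp\big(-n\lambda^2/4-\rho^2/(4\lambda)\big).
\]
Average this over $z\sim\pi$. The average of $e^{d_T(z)^2/4}u_z$ has squared
norm $\energy_1(\pi)$, so the Cauchy--Schwarz inequality gives
\[
 \log N_1(T)\le\log\|v\|^2+n\lambda^2/2+\rho^2/(2\lambda).
\]
Clearly $\|v\|^2\le\#T_0$. We also use the inequality
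$\E\exp\sup_{t\in S}(g^\top t-|t|^2/2)\le e^{w(S)}$, valid for all bounded $S$
\citep{vitale96}. For $S=T_0/b$ its left side is $\|v\|^2$, so
$\log\|v\|^2\le\sqrt2\,w(T_0)$. Choose $\lambda=(\rho^2/n)^{1/3}$, or let
$\lambda\to0$ if $\rho=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of (i)]
Put $s=8\sigma$. We cover $F$ by cells, apply Theorem~\ref{thm:bounded} in
each cell, and aggregate the resulting estimators.

\emph{Step 1: the cells.}
For $k\ge0$ let $t_k=5\cdot2^ks$. Let $P_k$ be a maximal subset of
$\{f\in F:\Delta(f)\le t_k^2\}$ with pairwise distances greater than $t_k$. A
cell is indexed by a pair $a=(k,z_a)$ with $z_a\in P_k$. We set $r_a=t_k$ and
$T_a=F(z_a,r_a)$. Every $f\in F$ lies in some $T_a$ with
\begin{equation}\label{eq:cell}
 r_a^2\le\max\big(25s^2,\,4\Delta(f)\big).
\end{equation}

Let $M_k(t)=\sup_z\#(P_k\cap B(z,t))$, so that $M_k(t_k/2)\le1$. For
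$t\ge t_k$, the set $P_k\cap B(z,t)$ is contained in $F(z,t)$. By $K(s)$ and
Lemma~\ref{lem:packing}, it can be covered by at most $e^{t^2/(16s^2)}$ balls
of radius $t/2$. Hence $M_k(t)\le e^{t^2/(16s^2)}M_k(t/2)$. With
$u_k=t_k^2/s^2=25\cdot4^k$, iteration gives $M_k(2^jt_k)\le e^{4^ju_k/12}$ for
$j\ge0$. Summing over dyadic shells around any point $z$,
\[
 \sum_{z'\in P_k}e^{-|z'-z|^2/s^2}
 \le e^{u_k/12}+\sum_{j\ge1}e^{4^ju_k/12-4^{j-1}u_k}\le2e^{u_k/12}.
\]
Since $\sum_k2e^{-11u_k/12}\le1$, we obtain
\begin{equation}\label{eq:kraft}
 \sum_a\exp\Big(-\frac{|z_a-z|^2+r_a^2}{s^2}\Big)\le1\qquad\text{for all }z\in\R^n .
\end{equation}

\emph{Step 2: one estimator in each cell.}
An estimator for $T_a$ may land far from $T_a$, so we need a risk bound that
also controls its distance to $z_a$. Dilate $T_a$ by a factor $2$ about $z_a$,
and apply \eqref{eq:upper} to the dilated set at noise level $2s$. This gives
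a map $v_a:\R^n\to\R^n$ with remainder $8s^2\log N_s(T_a)\le r_a^2/4$. Put
\[
 m_a=(z_a+v_a)/2,\qquad \ell_a(\cdot)=|m_a(\cdot)-\mu|^2+|m_a(\cdot)-z_a|^2 .
\]
For any $v$, the midpoint $m=(z_a+v)/2$ satisfies
\[
 |m-\mu|^2+|m-z_a|^2=\tfrac12|v-\mu|^2+\tfrac12|z_a-\mu|^2 .
\]
Use this identity with $v=v_a$ and with $v=2f-z_a$, where $f\in T_a$. We get
\begin{equation}\label{eq:local}
 \bar\ell_a:=\E\,\ell_a(\mu+2sg)\le|f-\mu|^2+|f-z_a|^2+r_a^2/8
 \le|f-\mu|^2+\tfrac98r_a^2 .
\end{equation}

\emph{Step 3: the aggregate.}
We split the observation by the randomization of \citet{nemirovski00}. With
$g$ independent of $y$, the vectors
\[
 y_1=y+\sqrt3\,\sigma g,\qquad y_2=y-\sigma g/\sqrt3
\]
are independent, with mean $\mu$ and coordinate variances $s^2/16$ and
$s^2/48$. Let $\eta_1,\eta_2,\dots$ be further independent vectors with law
$\mathcal N(0,(4-\frac1{16})s^2I_n)$. Each $y_1+\eta_l$ has noise level $2s$.
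For $j=(a,l)$ define
\[
 \hat\mu_j=m_a(y_1+\eta_l),\qquad c_j=|\hat\mu_j-z_a|^2+r_a^2/6+s^2\log l .
\]
We have $|\hat\mu_j-y_2|^2+c_j\ge|z_a-y_2|^2/2+r_a^2/6+s^2\log l$. By
\eqref{eq:kraft}, only finitely many of these numbers lie below any given
level. Let $\tilde\mu$ be the aggregate of Lemma~\ref{lem:Q}, computed with
the observation $y_2$. Write $\xi_2=y_2-\mu$. Expanding the squares in
\eqref{eq:Q}, we find for every index $j_0$
\begin{equation}\label{eq:basic}
 |\tilde\mu-\mu|^2\le|\hat\mu_{j_0}-\mu|^2+c_{j_0}+\sup_jW_j,
\end{equation}
where
$W_j=2\xi_2^\top(\hat\mu_j-\hat\mu_{j_0})-\frac12|\hat\mu_j-\hat\mu_{j_0}|^2-c_j$.

\emph{Step 4: a good index.}
Fix $f\in F$ and a cell $a$ that contains $f$ and satisfies \eqref{eq:cell}.
Let $l_0$ attain
\[
 U=\min_{l\ge1}\big(\ell_a(y_1+\eta_l)+s^2\log l\big),
\]
and take $j_0=(a,l_0)$. Then $|\hat\mu_{j_0}-\mu|^2+c_{j_0}=U+r_a^2/6$. Put
$G=\exp(-\ell_a(y_1+\eta_1)/s^2)$ and $\bar G=\E[G\mid y_1]$. By conditional
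independence, for all $t$,
\[
 \Prob(U>t\mid y_1)\le\exp\Big(-\sum_{l\ge1}\Prob\big(l\le e^{t/s^2}G\mid y_1\big)\Big)
 \le\exp\big(1-e^{t/s^2}\bar G\big)\le\frac{e^{-t/s^2}}{\bar G}.
\]
Here we used $\lfloor v\rfloor\ge v-1$ and $e^{1-v}\le1/v$.
Lemma~\ref{lem:borell} with $q=1$ gives $\E[1/\bar G]\le e^{\bar\ell_a/s^2}$.
Hence
\begin{equation}\label{eq:U}
 \Prob(U>\bar\ell_a+s^2x)\le e^{-x}.
\end{equation}

\emph{Step 5: the noise term.}
Condition on $y_1$ and on all the $\eta_l$. This fixes $j_0$ and all the
candidates, and leaves the law of $\xi_2$ unchanged. For $j=(a',l)$,
\[
 \E_{\xi_2}e^{6W_j/s^2}
 =l^{-6}\exp\Big(-\frac{\frac32|\hat\mu_j-\hat\mu_{j_0}|^2
   +6|\hat\mu_j-z_{a'}|^2+r_{a'}^2}{s^2}\Big)
 \le l^{-6}\exp\Big(-\frac{|z_{a'}-\hat\mu_{j_0}|^2+r_{a'}^2}{s^2}\Big),
\]
because $(A+B)^2\le\frac32A^2+6B^2$. By \eqref{eq:kraft}, the sum over $j$ is
at most $2$. Consequently
\begin{equation}\label{eq:W}
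 \Prob\big(\sup\nolimits_jW_j>s^2x\big)\le2e^{-6x}.
\end{equation}

\emph{Step 6: conclusion.}
By \eqref{eq:cell}, $(\frac98+\frac16)r_a^2\le6\Delta(f)+33s^2$. Write
$b_f=|f-\mu|^2+6\Delta(f)+33s^2$. Inequalities \eqref{eq:local}--\eqref{eq:W}
give
\[
 \Prob\big(|\tilde\mu-\mu|^2>b_f+2s^2x\big)\le3e^{-x},\qquad x\ge0 .
\]
By integration, $\E\exp(|\tilde\mu-\mu|^2/(4s^2))\le4\exp(b_f/(4s^2))$. Let
$\hat\mu$ be the average of $\tilde\mu$ over $g$ and the $\eta_l$. It is a
function of $y$ alone, and it satisfies the same bound by Jensen's inequality.
Taking the infimum over $f$ and using $4\log4\le6$,
\[
 4s^2\log\E_\mu\exp\frac{|\hat\mu-\mu|^2}{4s^2}
 \le\inf_{f\in F}\big(|f-\mu|^2+6\Delta(f)\big)+39s^2 .
\]
Since $39s^2\le C_0\sigma^2$, Markov's inequality gives \eqref{eq:main} and
Jensen's inequality gives the bound in expectation.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $T=\{f\in F:|f-z|\le r,\ 33\Delta(f)\le r^2\}$ be nonempty. By
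\eqref{eq:soi}, $\price_\sigma(T)\le r^2/33$. The values $s=\sigma/8$ and
$\theta=32/33$ satisfy $2s^2\theta^2\le(1-\theta)\sigma^2$. Then
\eqref{eq:lower} gives $\frac{64}{33}s^2\log N_s(T)\le\frac2{33}r^2$, which is
the required inequality.
\end{proof}

\section{Technical Lemmas}

The first lemma is the key step. It passes from a second moment to a bound on
an expected logarithm. Its proof uses the space of entire functions of
\citet{bargmann61}, and a minimum norm duality of the kind used for the cutoff
rate by \citet{dalai13}. Imaginary noise was used by \citet{lns99} to estimate
polynomials without bias. Here it is combined with subharmonicity.

\begin{lemma}\label{lem:complex}
Let $A\subset\R^n$ be nonempty and let $b:A\to\R$. Suppose that
\[
 V=\inf_\pi\E\exp\Big(\frac{Z^\top Z'-b(Z)-b(Z')}2\Big)>0,
\]
where $Z,Z'$ are independent with a finitely supported law $\pi$ on $A$. Then
there is a measurable $L:\R^n\to(0,\infty]$ with $\E L(g)=1$ such that, for
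all $z\in A$, the variable $\log L(z+g)$ is integrable and
\[
 \E\log L(z+g)\ge b(z)+\log V .
\]
\end{lemma}

\begin{proof}
For $m\in\{0,1,\dots\}^n$ and $z\in\mathbf C^n$, put
$\varphi_m(z)=\prod_{k\le n}z_k^{m_k}/\sqrt{2^{m_k}m_k!}$. The sequence
$\varphi(z)=(\varphi_m(z))_m$ has squared $\ell^2$ norm $e^{|z|^2/2}$, and
$\langle\varphi(z),\varphi(z')\rangle=e^{z^\top z'/2}$ for real $z,z'$. In the
real space $\ell^2$, let $v$ be the point of smallest norm in the closed
convex hull of $\{e^{-b(z)/2}\varphi(z):z\in A\}$. Then $\|v\|^2=V$, and
$\langle v,v'\rangle\ge V$ for all $v'$ in this hull. Define
\[
 \Phi(z)=V^{-1/2}\sum_mv_m\varphi_m(z).
\]
By the Cauchy--Schwarz inequality, the series converges locally uniformly.
Thus $\Phi$ is entire, and
\begin{equation}\label{eq:Phi}
 |\Phi(z)|\le e^{|z|^2/4}\quad(z\in\mathbf C^n),\qquad
 \Phi(z)\ge\sqrt V e^{b(z)/2}\quad(z\in A).
\end{equation}

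Let $g'$ be an independent copy of $g$. Put $\zeta=g+\ii g'$ and
$L(y)=\E_{g'}|\Phi(y+\ii g')|^2$. The variables $\varphi_m(\zeta)$ are
orthonormal, so $\E L(g)=\E|\Phi(\zeta)|^2=1$. A nonzero entire function
cannot vanish on all of $y+\ii\R^n$, so $L>0$.

Fix $z\in A$. The positive part of $\log|\Phi(z+\zeta)|$ is integrable by
\eqref{eq:Phi}. So is that of $\log L(z+g)$, because
$\E L(z+g)^{1/2}=\E[L(g)^{1/2}e^{z^\top g-|z|^2/2}]$ is finite by the
Cauchy--Schwarz inequality. The law of $\zeta$ is invariant under
multiplication by $e^{\ii t}$. For fixed $\zeta$, the function
$u\mapsto\log|\Phi(z+u\zeta)|$ is subharmonic on $\mathbf C$. Jensen's
inequality and the sub-mean value property now give
\[
 \E\log L(z+g)\ge2\,\E\log|\Phi(z+\zeta)|
 =2\,\E\int_0^{2\pi}\log|\Phi(z+e^{\ii t}\zeta)|\,\frac{dt}{2\pi}
 \ge2\log\Phi(z).
\]
The last term is at least $b(z)+\log V$ by \eqref{eq:Phi}.
\end{proof}

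The next lemma converts a predictive density into an estimator, in the spirit
of \citet{yb99}. Its proof follows the coordinatewise transport of
\citet{talagrand96}.

\begin{lemma}\label{lem:transport}
Let $\sigma=1$ and let $Q$ be a probability measure on $\R^n$ with an almost
everywhere positive density. There is an estimator such that
$\E_\mu|\hat\mu-\mu|^2\le2\KL(\Prob_\mu\|Q)$ for all $\mu$.
\end{lemma}

\begin{proof}
Let $\gamma=\mathcal N(0,1)$ and let $Q_k(\cdot\mid y_{<k})$ be the
conditional law of $y_k$ under $Q$ given the earlier coordinates. For almost
every $y_{<k}$ it has a positive density. There is thus an increasing
bijection $\Psi_k(y_{<k},\cdot)$ of $\R$ that maps it to $\gamma$. Put
$\hat\mu=y-\Psi(y)$, so that $\hat\mu-\mu=\xi-\Psi(y)$.

Under $\Prob_\mu$ and given $y_{<k}$, the variable $\xi_k$ has law $\gamma$,
and $\Psi_k(y)$ is an increasing function of $\xi_k$. Let $\nu_k$ be its
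conditional law. The increasing coupling is optimal for the quadratic
Wasserstein distance $\mathcal W_2$ on the line, and
$\mathcal W_2(\nu,\gamma)^2\le2\KL(\nu\|\gamma)$ for every $\nu$
\citep{talagrand96}. Hence
\[
 \E_\mu\big[(\xi_k-\Psi_k(y))^2\mid y_{<k}\big]\le2\KL(\nu_k\|\gamma)
 =2\KL\big(\mathcal N(\mu_k,1)\,\|\,Q_k(\cdot\mid y_{<k})\big).
\]
Take expectations, sum over $k$, and use the chain rule for $\KL$.
\end{proof}

Second moments have been used to bound the overlap of two posterior draws in
particular models, for instance by \citet{banks18}. We need the following
general inequality.

\begin{lemma}\label{lem:replica}
Let $\mu$ have a finitely supported law $\pi$, let $y$ follow
\eqref{eq:model}, and let $\mu'$ be a conditionally independent copy of $\mu$
given $y$. The law $\nu$ of $(\mu,\mu')$ satisfies
$\KL(\nu\|\pi\otimes\pi)\le\E\,\mu^\top\mu'/\sigma^2$.
\end{lemma}

\begin{proof}
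Let $L_\mu=d\Prob_\mu/d\Prob_0$ and $\bar L=\sum_\mu\pi(\mu)L_\mu$. The law of
$(\mu,\mu',y)$ is
\[
 \pi(\mu)\pi(\mu')\frac{L_\mu L_{\mu'}}{\bar L}\,\Prob_0(dy)
 =\frac{e^{\mu^\top\mu'/\sigma^2}}{\bar L(y)}\;
 \pi(\mu)\pi(\mu')\,\Prob_{\mu+\mu'}(dy).
\]
Its divergence from the probability measure
$\pi(\mu)\pi(\mu')\Prob_{\mu+\mu'}(dy)$ is therefore
$\E\,\mu^\top\mu'/\sigma^2-\E\log\bar L(y)$. The last expectation is the
divergence of the law of $y$ from $\Prob_0$, so it is nonnegative. Discarding
$y$ cannot increase a divergence.
\end{proof}

\begin{lemma}\label{lem:packing}
Let $t\ge5s$ and suppose that $s^2\log N_s(T)\le t^2/32$. Then every subset of
$T$ with pairwise distances greater than $t/2$ has at most $e^{t^2/(16s^2)}$
points. In particular, that many balls of radius $t/2$ cover $T$.
\end{lemma}

\begin{proof}
Put $\delta=e^{-t^2/(32s^2)}\le1/2$. The uniform law on $M$ such points gives
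$\delta\le1/N_s(T)\le1/M+\delta^2$. Thus $1/M\ge\delta-\delta^2\ge\delta^2$. A
maximal such subset provides the centers of a cover.
\end{proof}

The following is the optimality condition of $Q$-aggregation
\citep{drz12,bellec16}, written for a countable family.

\begin{lemma}\label{lem:Q}
Let $y\in\R^n$ and let $(\hat\mu_j,c_j)$ be a nonempty countable family in
$\R^n\times[0,\infty)$. Suppose that $\{j:|\hat\mu_j-y|^2+c_j\le t\}$ is
finite for all $t$. There is a finite convex combination
$\tilde\mu=\sum_j\theta_j\hat\mu_j$ such that, for all $k$,
\begin{equation}\label{eq:Q}
 |\tilde\mu-y|^2+\sum_j\theta_j\big(c_j+\tfrac12|\hat\mu_j-\hat\mu_k|^2\big)
 \le|\hat\mu_k-y|^2+c_k .
\end{equation}
\end{lemma}

\begin{proof}
Translate so that $y=0$. Let $t_0=\min_j(|\hat\mu_j|^2+c_j)$ and
$J=\{j:|\hat\mu_j|^2+c_j\le16t_0\}$. Let $\theta$ minimize
\[
 H(\theta)=\tfrac12\Big|\sum_j\theta_j\hat\mu_j\Big|^2
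 +\sum_j\theta_j\big(\tfrac12|\hat\mu_j|^2+c_j\big)
\]
over the probability vectors on $J$. The resulting $\tilde\mu$ is unique by
strict convexity, and it depends measurably on the data. Inequality
\eqref{eq:Q} is equivalent to
\[
 |\tilde\mu|^2+\sum_j\theta_j\big(\tfrac12|\hat\mu_j|^2+c_j\big)
 \le\tilde\mu^\top\hat\mu_k+\tfrac12|\hat\mu_k|^2+c_k .
\]
For $k\in J$ this is the first order condition. For $k\notin J$, use
$H(\theta)\le t_0$. The left side is then at most $2t_0$, and so is
$|\tilde\mu|^2$. The right side is at least
$\frac14(|\hat\mu_k|^2+c_k)-|\tilde\mu|^2\ge2t_0$.
\end{proof}

The last lemma is the reverse hypercontractive inequality of
\citet{borell82}, between the exponents $0$ and $-q$; see also \citet{mos13}.
We use it to amplify probabilities, as do \citet{lhv20}.

\begin{lemma}[\citealp{borell82}]\label{lem:borell}
Let $Y,Y'$ be independent Gaussian vectors with covariances $a^2I_n$ and
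$b^2I_n$, and let $0<q\le b^2/a^2$. If $G$ is a positive function of $Y+Y'$
with $\log G$ integrable, then
\[
 \E\big[\,\E[G\mid Y]^{-q}\,\big]\le\exp\big(-q\,\E\log G\big).
\]
\end{lemma}

\end{document}
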